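\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem,hyperref}

\title[K-theory of $p$-adic groups via lattices]{Algebraic K-theory of reductive $p$-adic groups\\ via modules over lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hecke algebras, algebraic K-theory, Farrell--Jones Conjecture, d\'evissage}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\Ob}{\mathbf{Ob}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\COP}{\mathcal{C}\mathrm{op}}
\DeclareMathOperator{\GL}{GL}
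\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\thesubsection}{\arabic{section}.{\sc\alph{subsection}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\begin{document}

\begin{abstract}
Bartels and L\"uck proved the $\COP$-Farrell--Jones Conjecture for reductive $p$-adic groups using controlled algebra and the geodesic flow on the Bruhat--Tits building. We give a short algebraic proof. It is an induction on dimension, in which equivariant modules over the poset of lattices are filtered by the rank of their support. The argument applies directly to all closed subgroups of $\GL_n(F)$, and it does not need the uniform bounds in the regularity assumption.
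\end{abstract}

\maketitle

\section{Introduction}

For a regular coefficient ring containing $\IQ$, the Farrell--Jones Conjecture~\cite{FJ} predicts that the K-theory of a group ring is assembled from the finite subgroups. Bartels and L\"uck~\cite{BL} formulated the analogous statement for totally disconnected groups, with compact open subgroups in place of finite ones, and established it for reductive $p$-adic groups. One consequence is that $K_0$ of the Hecke algebra of such a group is generated by compactly induced representations.

This paper contains a proof of their theorem that stays within module theory. From K-theory it uses four general results: localization, additivity, d\'evissage and the fundamental theorem.

\subsection{The $\COP$-Farrell--Jones Conjecture}
Let $G$ be a td-group, i.e., a second countable, locally compact, totally disconnected Hausdorff group. A Hecke category $\calb$ with $G$-support determines $\IZ$-linear categories $\calb[G/U]$ for the open subgroups $U$, and a $G$-homology theory whose value on $G/U$ is their K-theory; see Subsection~\ref{subsec:Hecke}. The $\COP$-assembly map is
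\begin{equation}\label{eq:assembly}
 H^G_*(E_{\COP}(G);\bfK_\calb)\to H^G_*(G/G;\bfK_\calb)=K_*(\calb),
\end{equation}
where $E_{\COP}(G)$ is the classifying space for the family of compact open subgroups. Let $F$ be a non-Archimedean local field.

\begin{theorem}\label{thm:main}
Let $G$ be a td-group with a proper continuous homomorphism $\alpha\colon G\to\GL_n(F)$. Let $\calb$ be a Hecke category with $G$-support such that $\calb[G/U]_\oplus[\IZ^d]$ is regular coherent for all compact open subgroups $U$ and all $d\ge0$. Then~\eqref{eq:assembly} is an isomorphism in all degrees.
\end{theorem}

A reductive $p$-adic group, connected or not, is a closed subgroup of some $\GL_n(F)$. Condition (Reg) of~\cite{BL} is our hypothesis together with a bound, independent of $U$, on the lengths of the resolutions. So Theorem~\ref{thm:main} contains the main result~\cite[Thm.~1.11]{BL}. It also contains the extension of that result to groups that are closed subgroups of reductive groups modulo a compact normal subgroup~\cite{BLinh}.

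\subsection{Hecke algebras with regular coefficients}
Call a ring \emph{regular} if it is right noetherian and each finitely generated right module has finite projective dimension. The following is proved in~\cite[Cor.~1.8]{BL} for uniformly regular rings, and a footnote there suggests that regularity should suffice.

\begin{corollary}
Let $G$ be as in Theorem~\ref{thm:main} and let $R$ be a regular ring containing $\IQ$. Then the assembly map $H^G_*(E_{\COP}(G);\bfK_R)\to K_*(\calh(G;R))$ is an isomorphism.
\end{corollary}

\begin{proof}
This map is~\eqref{eq:assembly} for the Hecke category $\calb(G;R)$ of~\cite[Ex.~3.3]{BL}. Modules over $\calb(G;R)[G/U]_\oplus[\IZ^d]$ are the non-degenerate right modules over $\calh(U;R)[\IZ^d]$. A finitely presented one lives on a direct factor $R[U/N][\IZ^d]$ with $N$ open and normal in $U$. This ring is regular by the theorems of Maschke and Hilbert.
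\end{proof}

\subsection{Modules over lattices}
The idea is to present a smooth representation as the colimit of an equivariant diagram indexed by the lattices in $V=F^n$. Such a diagram has a stalk at every compact submodule of $V$ over the ring of integers, and the stalk at $0$ is the colimit. We filter the category of diagrams by the smallest rank at which there is a non-zero stalk. The quotient in rank $0$ is the category we want to understand. The quotient in rank $k\ge1$ consists of torsion diagrams on a $k$-dimensional subspace $W$, equivariant for the stabilizer of $W$. This stabilizer acts on $V/W$, so these quotients satisfy the conjecture by induction on the dimension.

We may therefore replace representations by diagrams. Doing so for both $V$ and $V^*$ leads to diagrams indexed by pairs of lattices. On pairs, the sum of the two volumes is an invariant height function. K-theory splits according to height, and each summand comes from compact open subgroups. The induction starts with d\'evissage, which is where regularity is needed.

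\subsection{Comparison with earlier work}
To our knowledge~\cite{BL} contains the only previous proof in higher rank. It extends controlled algebra to td-groups, formulates a conjecture for compact-by-cyclic subgroups, and proves that conjecture by means of a homotopy coherent transfer and of long thin covers of a flow space~\cite{BLflow}. It then passes to compact open subgroups using~\cite{BLnil}, which rests on the Farrell--Jones Conjecture for $\IZ^d$. None of these steps occurs here, and we take only definitions from~\cite{BL} for the proof of Theorem~\ref{thm:main}. On the other hand, the intermediate conjecture of~\cite{BL} also covers non-regular coefficients, and we do not reprove it.

Combining localization with d\'evissage is the method of Quillen's fundamental theorem~\cite{Quillen}, to which our proof essentially reduces for $n=1$, and of Waldhausen's work on groups acting on trees~\cite{Waldhausen}. The closest predecessor is T\"onies~\cite{Toenies}, who used Waldhausen's method for Hecke algebras of rank one groups with regular coefficients. Our filtration imitates the filtration of coherent sheaves by codimension of support. Lattices of smaller rank appear as boundary points of the building in Werner~\cite{Werner}. A compactification of the category of smooth representations, with boundary indexed by parabolic subgroups, was introduced by Bezrukavnikov and Kazhdan~\cite{BK}. The ring in Section~\ref{sec:dictionary} is a smash product in the spirit of Cohen--Montgomery~\cite{CM}, and its multiplication is a variant of the diagonal tensor product of~\cite{BL,BLinh}.

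\subsection{Overview}
Section~\ref{sec:prelim} collects conventions and the results we quote. Section~\ref{sec:cats} constructs the categories of diagrams. Section~\ref{sec:framework} states four propositions and deduces Theorem~\ref{thm:main} from them. They are proved in Sections~\ref{sec:loc} to~\ref{sec:dictionary}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Groups and lattices}
Let $\calo$ be the ring of integers of $F$, let $\varpi$ be a uniformizer, and put $\Gamma:=\GL_n(F)$. Throughout, $H$ is a closed subgroup of $\Gamma$. An action on a set is \emph{smooth} if its isotropy groups are open. A \emph{representation} of $H$ is a finite-dimensional $F$-vector space $V$ with a continuous linear action. The lattices in $V$, ordered by inclusion, form a smooth $H$-poset $\call(V)$; for $V=0$ this is a point. A compact subgroup of $\Gamma$ fixes a lattice in every representation, and it normalizes arbitrarily small compact open subgroups of $\Gamma$.

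We call $H$ \emph{locally elliptic} if each compact subset lies in a compact subgroup. Equivalently, $H$ is an increasing union of compact open subgroups. This property passes to closed subgroups.

\subsection{Module categories}
Modules over a $\IZ$-linear category are contravariant additive functors to abelian groups. Let $\calm$ be such a module category, i.e., a Grothendieck category with a set of finitely generated projective generators. The compact objects of its derived $\infty$-category $D(\calm)$ are the perfect complexes. We call $\calm$ \emph{regular coherent} if every finitely presented object is perfect, i.e., has a finite resolution by finitely generated projectives. In this case the standard t-structure restricts to a bounded t-structure on the perfect complexes, whose heart consists of the finitely presented objects. An additive category is regular coherent if its module category is.

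\subsection{K-theory}
We write $\bfK$ for non-connective K-theory of small stable $\infty$-categories. It preserves filtered colimits, and the K-theory of a $\IZ$-linear category is that of its perfect complexes~\cite{BGT,Schlichting}. We use the following results.
\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item\label{K:loc} \emph{Localization}~\cite{Neeman,Schlichting,BGT}. Let $r\colon\cald\to\cald''$ be a functor of compactly generated stable $\infty$-categories with a fully faithful right adjoint. Assume that its kernel $\cald'$ is generated by compact objects of $\cald$. Then $r$ preserves compact objects, and the subcategories of compact objects give a fibration sequence $\bfK(\cald'^{\,c})\to\bfK(\cald^c)\to\bfK(\cald''^{\,c})$.
\item\label{K:add} \emph{Additivity}~\cite{BGT}. Let $\calc$ be generated by thick subcategories $\calc_m$, $m\in\IZ$, such that all maps from objects of $\calc_m$ to objects of $\calc_{m'}$ vanish for $m>m'$. Then $\bigoplus_m\bfK(\calc_m)\to\bfK(\calc)$ is an equivalence.
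\item\label{K:dev} \emph{D\'evissage}~\cite[Thm.~1.3]{BuL}. Let $i\colon\calc\to\calc'$ be an exact functor of idempotent complete stable $\infty$-categories whose image generates $\calc'$ as a thick subcategory. Assume that $\calc$ has a bounded t-structure and that $i$ is fully faithful on its heart. Then $i$ induces isomorphisms on $K_j$ for $j\ge0$. This combines Quillen's d\'evissage with Barwick's theorem of the heart.
\item\label{K:Bass} \emph{Fundamental theorem}~\cite{Saunier}. For $\IZ$-linear $\calc$ the spectrum $\Sigma\bfK(\calc)$ is naturally a retract of $\bfK(\calc\otimes_\IZ\Perf\IZ[t^{\pm1}])$.
\end{enumerate}

\subsection{Hecke categories and the assembly map}\label{subsec:Hecke}
A Hecke category with $G$-support is a small $\IZ$-linear category $\calb$ in which each morphism $\varphi$ has a compact support $\supp\varphi\subseteq G$. One puts $\supp B:=\supp\id_B$. Of the axioms in~\cite[Def.~3.1, 3.2]{BL} we need the following.
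\begin{enumerate}[label=(H\arabic*),leftmargin=*]
\item\label{H:supp} $\supp\varphi$ is empty if and only if $\varphi=0$. Moreover $\supp(\varphi\pm\psi)\subseteq\supp\varphi\cup\supp\psi$ and $\supp(\psi\circ\varphi)\subseteq\supp\psi\cdot\supp\varphi$.
\item\label{H:sub} $\supp B$ is a subgroup, and $\supp\varphi=\supp B'\cdot\supp\varphi\cdot\supp B$ for $\varphi\colon B\to B'$.
\item\label{H:add} If $\supp\varphi$ is the disjoint union of closed sets $D_1,D_2$ with $\supp B'\cdot D_i\cdot\supp B=D_i$, then $\varphi=\varphi_1+\varphi_2$ with $\supp\varphi_i=D_i$.
\item\label{H:cof} For each open subgroup $L$ of $\supp B$, the object $B$ is a retract of an object with support $L$, by two morphisms with support $\supp B$.
\end{enumerate}
For a smooth $G$-set $X$, the objects of $\calb[X]$ are the pairs $(B,t)$ with $t\in X$ and $\supp B\subseteq G_t$. The morphisms $(B,t)\to(B',t')$ are the $\varphi\colon B\to B'$ with $\supp\varphi\subseteq\{g\mid gt=t'\}$. The subscript $\oplus$ adds finite sums, and $[\IZ^d]$ adjoins $d$ central invertible variables to the morphisms. The homology theory in~\eqref{eq:assembly} is the one associated to $G/U\mapsto\bfK(\calb[G/U])$ by~\cite{DL}.

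Let $T$ be the set of lattices in $F^n$. For a functor $\bfE$ from smooth $H$-sets to spectra, the simplicial set $T^{\bullet+1}$ gives an \emph{obstruction spectrum}
\[
 \Ob(\bfE):=\operatorname{cofib}\big(|\bfE(T^{\bullet+1})|\to\bfE(\ast)\big).
\]
This construction preserves fibration sequences and colimits in $\bfE$. If $H$ is compact, then $\Ob(\bfE)\simeq0$, because a fixed point in $T$ provides an extra degeneracy.

Let $G$ act on $T$ through the proper homomorphism $\alpha$. The isotropy groups are compact open and every compact subgroup has a fixed point, so $|T^{\bullet+1}|$ is a model for $E_{\COP}(G)$. The functor $X\mapsto\bfK(\calb[X])$ takes disjoint unions to sums. Hence~\eqref{eq:assembly} is an isomorphism if and only if $\Ob(\bfK(\calb[-]))\simeq0$.

\section{The categories $\calc_H(A;Y)$}\label{sec:cats}

\subsection{$H$-rings}
Rings are assumed to have local units: each finite subset of $A$ lies in $eAe$ for some idempotent $e$. Modules are left modules with $AM=M$. If $H$ acts smoothly on $A$, we write $\calm_H(A)$ for the category of $A$-modules with a smooth $H$-action satisfying $h(am)=(ha)(hm)$.

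\begin{definition}
We call $A$ an \emph{$H$-ring} if $M\mapsto M^K$ is exact on $\calm_K(A)$ for every compact subgroup $K\subseteq H$. An $H$-ring is \emph{regular} if $\calm_K(A[\IZ^d])$ is regular coherent for all such $K$ and all $d\ge0$.
\end{definition}

Both properties pass from $H$ to closed subgroups and from $A$ to $A[\IZ^d]$. Until the end of Section~\ref{sec:dev}, $A$ denotes an $H$-ring.

\subsection{Modules over posets}
Let $Y$ be a smooth $H$-poset; sets are regarded as trivially ordered. An object of $\calm_H(A;Y)$ is an object $M$ of $\calm_H(A)$ with a decomposition $M=\bigoplus_{y\in Y}M(y)$ into $A$-modules such that $hM(y)=M(hy)$, together with functorial, equivariant, $A$-linear restriction maps
\[
 M(y)\to M(y'),\quad m\mapsto m|_{y'}\qquad(y'\le y).
\]
Thus $\calm_H(A;Y)=\calm_H(A\langle Y\rangle)$ for the incidence ring $A\langle Y\rangle$. This is again an $H$-ring, since $M^K\cong\bigoplus_{y\in K\backslash Y}M(y)^{K_y}$.

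For a convex subset $C\subseteq Y$ let $\IZ_C$ be the diagram that is constant with value $\IZ$ on $C$ and zero elsewhere. If a compact open subgroup $U\subseteq H$ fixes $y$ and an idempotent $e\in A$, then
\[
 \sfP(e,U,y):=\ind_U^H\big(Ae\otimes\IZ_{\{y'\le y\}}\big)
\]
represents the exact, sum-preserving functor $M\mapsto(eM(y))^U$. These objects are therefore finitely generated projective generators. Induction from an open subgroup is exact and takes generators to generators. If $H$ is compact, then restriction to a closed subgroup and evaluation $M\mapsto M(y)\in\calm_{H_y}(A)$ take generators to finite sums of generators, by the double coset formula.

\begin{lemma}\label{lem:finite}
Let $K\subseteq H$ be a compact subgroup. Let $Q\subseteq Y$ be finite and $K$-invariant, such that for each $y\in Y$ the set $\{q\in Q\mid q\ge y\}$ is empty or has a least element $\bar y$. For $N\in\calm_K(A;Q)$ define $j_!N\in\calm_K(A;Y)$ by $j_!N(y)=N(\bar y)$, and by $0$ if $\bar y$ does not exist. If each $N(q)\in\calm_{K_q}(A)$ is perfect, then $j_!N$ is perfect.
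\end{lemma}

\begin{proof}
The functor $j_!$ is exact and sends $\sfP(e,U,q)$ to $\sfP(e,U,q)$, so we may assume $Y=Q$. We allow $N$ to be a complex with perfect values, and induct on the size of a $K$-invariant, downward closed subset $Q'$ outside of which $N$ is acyclic. Let $q$ be maximal in $Q'$. The canonical map $\ind_{K_q}^K(N(q)\otimes\IZ_{\{q'\le q\}})\to N$ has perfect source and is an isomorphism on the orbit $Kq$. Its cone has perfect values and is acyclic outside $Q'\setminus Kq$.
\end{proof}

An interval $Q=\{L\mid L_0\subseteq L\subseteq L_1\}$ in $\call(V)$ between $K$-invariant lattices satisfies the hypothesis, with $\bar L=L+L_0$ for $L\subseteq L_1$. So do products of such intervals.

\begin{lemma}\label{lem:regular}
If $A$ is regular and $V$ is a representation of $H$, then $A\langle\call(V)\rangle$ is regular.
\end{lemma}

\begin{proof}
As $A[\IZ^d]$ is regular too, it suffices to show that a finitely presented $M\in\calm_K(A;\call(V))$ is perfect for compact $K$. The finitely many lattices occurring in a presentation by generators lie in an interval $Q$ as above. Then $M=j_!(M|_Q)$, since this holds for the generators in question and both sides are exact in $M$. The values $M(q)$ are finitely presented, hence perfect. Now apply Lemma~\ref{lem:finite}.
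\end{proof}

\subsection{Support conditions}
Let $M$ be a diagram on $\call(V)$ and let $\Lambda\subseteq V$ be a compact $\calo$-submodule. The \emph{stalk} of $M$ at $\Lambda$ is the filtered colimit $\colim_{L\supseteq\Lambda}M(L)$. It can be computed along any decreasing sequence of lattices with intersection $\Lambda$, such as $\Lambda+\varpi^aL$ for a fixed lattice $L$.

\begin{definition}
A \emph{shape} for $H$ is a product
\[
 Y=S\times\call^{k_1}(V_1)\times\dots\times\call^{k_l}(V_l),
\]
where $S$ is a smooth $H$-set, the $V_i$ are representations, and $\call^{k_i}(V_i)$ denotes the poset $\call(V_i)$ labelled with an integer $0\le k_i\le\dim V_i$. It is a \emph{torsion shape} if $k_i=\dim V_i$ for all $i$.

Let $\cals_H(A;Y)\subseteq\calm_H(A;Y)$ consist of the $M$ such that, for each $i$ and all values of the other variables, the stalks in the $i$-th variable vanish at all $\Lambda$ of rank less than $k_i$. Let $\cald_H(A;Y)$ be the localizing subcategory of $D(\calm_H(A;Y))$ generated by $\cals_H(A;Y)$, and let $\calc_H(A;Y)$ be its subcategory of compact objects.
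\end{definition}

The class $\cals_H(A;Y)$ is closed under subobjects, quotients, extensions and sums. Every bounded complex with homology in it belongs to $\cald_H(A;Y)$. The label $0$ imposes no condition, so
\begin{equation}\label{eq:absorb}
 \calc_H(A;Y\times\call^0(V))=\calc_H(A\langle\call(V)\rangle;Y).
\end{equation}

For $a\ge1$ let $C^k_a(L)$ be the set of lattices $L'\subseteq L$ that are not contained in $\Lambda+\varpi^aL$ for any submodule $\Lambda\subseteq L$ of rank less than $k$. By the elementary divisor theorem,
\begin{equation}\label{eq:top}
 C_a^{\dim V}(L)=\{L'\mid\varpi^{a-1}L\subseteq L'\subseteq L\}.
\end{equation}
For $y=(s,L_1,\dots,L_l)$ put $C_a(y):=\{s\}\times\prod_iC_a^{k_i}(L_i)$. This set is upward closed in $\{y'\le y\}$, so we obtain a quotient of $\sfP(e,U,y)$,
\[
 \sfP_a(e,U,y):=\ind_U^H\big(Ae\otimes\IZ_{C_a(y)}\big).
\]

\begin{lemma}\label{lem:generators}
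The $\sfP_a(e,U,y)$ are perfect, and they generate $\cald_H(A;Y)$. In particular they generate $\calc_H(A;Y)$ as a thick subcategory.
\end{lemma}

\begin{proof}
Whether $L'\subseteq L$ lies in $C_a^k(L)$ depends only on $L'+\varpi^aL$. So Lemma~\ref{lem:finite}, applied to $U$ and the product of the intervals from $\varpi^aL_i$ to $L_i$, shows that $\sfP_a(e,U,y)$ is perfect. It lies in $\cals_H(A;Y)$, because $\Lambda+\varpi^bL\notin C_a^k(L)$ if $\Lambda$ has rank less than $k$ and $b\ge a$.

Let $M\in\cals_H(A;Y)$ and $m\in(eM(y))^U$. Fix $i$ with $k_i\ge1$. For a tuple $v\in L_i^{\,k_i-1}$ with span $\Lambda_v$, there is an $a$ such that $m$ restricts to zero on $\Lambda_v+\varpi^aL_i$ in the $i$-th variable. This lattice depends only on $v$ modulo $\varpi^aL_i$. By compactness of $L_i$, one $a$ works for all $v$, and then one works for all $i$. Thus $m|_{y'}=0$ for all $y'\le y$ outside $C_a(y)$, and the map $\sfP(e,U,y)\to M$ given by $m$ factors over $\sfP_a(e,U,y)$.

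Hence every object of $\cals_H(A;Y)$ is a quotient of a sum of $\sfP_a$'s. The kernel is again in $\cals_H(A;Y)$, so every object has a resolution by such sums.
\end{proof}

A map $X\to X'$ of smooth $H$-sets induces an exact functor $\calm_H(A;Y\times X)\to\calm_H(A;Y\times X')$ by summing over the fibers. It merely coarsens the decomposition of $M$, so this is strictly functorial, and it takes $\sfP_a$'s to $\sfP_a$'s. We define
\[
 \Ob_H(A;Y):=\Ob\big(X\mapsto\bfK(\calc_H(A;Y\times X))\big).
\]

\section{Formal framework of the proof}\label{sec:framework}

\subsection{Four propositions}
In the first three, $Y$ is a shape and $V$ is a representation of $H$.

\begin{proposition}[Localization]\label{prop:loc}
Assume that $H\to\GL(V)$ is surjective. Let $W\subseteq V$ be a subspace of dimension $k$ with stabilizer $H_W$. Then there is a fibration sequence
\[
 \Ob_H(A;Y\times\call^{k+1}(V))\to\Ob_H(A;Y\times\call^k(V))\to\Ob_{H_W}(A;Y\times\call^k(W)),
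\]
whose first term is to be read as $0$ if $k=\dim V$.
\end{proposition}

\begin{proposition}[Additivity]\label{prop:add}
Let $S_V$ be the $H$-set underlying $\call(V)\times\call(V^*)$. Then
\[
 \Ob_H(A;Y\times S_V)\simeq\Ob_H(A;Y\times\call^0(V)\times\call^0(V^*)).
\]
\end{proposition}

\begin{proposition}[D\'evissage]\label{prop:dev}
If $A$ is regular and $Y$ is a torsion shape with locally elliptic isotropy groups, then $\Ob_H(A;Y)\simeq0$.
\end{proposition}

\begin{proposition}[Coefficients]\label{prop:dictionary}
For $G$, $\alpha$ and $\calb$ as in Theorem~\ref{thm:main} there are a regular $\Gamma$-ring $A$ and an equivalence $\bfK(\calb[X])\simeq\bfK(\calc_\Gamma(A;X))$, natural in the smooth $\Gamma$-set $X$.
\end{proposition}

\subsection{The induction}

\begin{theorem}\label{thm:induction}
Let $V$ be a representation such that $H\to\GL(V)$ is surjective. Let $Y$ be a torsion shape such that the isotropy groups of $Y\times\call(V)$ are locally elliptic. Then $\Ob_H(A;Y)\simeq0$ for every regular $H$-ring $A$.
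\end{theorem}

\begin{proof}[Proof modulo the propositions]
We induct on $\dim V$, for all $H$, $Y$ and $A$ at once. For $V=0$ this is Proposition~\ref{prop:dev}.

Let $W\subseteq V$ have dimension $k\ge1$. We claim that the group $H_W$, its representation $V/W$ and the torsion shape $Y\times\call^k(W)$ satisfy the hypotheses. The map $H_W\to\GL(V/W)$ is surjective. Let $J\subseteq H_W$ be the isotropy group of $(y,\Lambda,\bar L)\in Y\times\call(W)\times\call(V/W)$, and let $C\subseteq J$ be compact. Lift $\bar L$ to a lattice $L'$ in a complement of $W$. The off-diagonal blocks of the elements of $C$ are bounded, so $C$ fixes the lattice $L=\varpi^{-a}\Lambda\oplus L'$ for large $a$. Thus $C$ lies in the isotropy group of $(y,L)$, and therefore in a compact subgroup $K$. Then $K\cap J$ is a compact subgroup of $J$ containing $C$. This proves the claim.

By induction, the third term in Proposition~\ref{prop:loc} vanishes for all $k\ge1$. Descending from $k=\dim V$ we find $\Ob_H(A;Y\times\call^1(V))\simeq0$. The case $k=0$ now gives
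\begin{equation}\label{eq:insert}
 \Ob_H(A;Y)\simeq\Ob_H(A;Y\times\call^0(V)).
\end{equation}
The dual $V^*$ satisfies the same hypotheses as $V$, and $A\langle\call(V)\rangle$ is regular by Lemma~\ref{lem:regular}. So~\eqref{eq:insert} holds for this representation and this ring as well. Using~\eqref{eq:absorb} and Proposition~\ref{prop:add} we obtain
\[
 \Ob_H(A;Y)\simeq\Ob_H(A;Y\times\call^0(V)\times\call^0(V^*))\simeq\Ob_H(A;Y\times S_V).
\]
The torsion shape $Y\times S_V$ has locally elliptic isotropy groups, so the last term vanishes by Proposition~\ref{prop:dev}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} modulo the propositions]
Apply Theorem~\ref{thm:induction} to $H=\Gamma$, $V=F^n$, $Y=\ast$ and the ring from Proposition~\ref{prop:dictionary}. It gives $\Ob(\bfK(\calb[-]))\simeq0$.
\end{proof}

\section{Localization}\label{sec:loc}

We prove Proposition~\ref{prop:loc}. Put $P:=H_W$. As $H$ is second countable and acts transitively on the Grassmannian of $k$-planes in $V$, the space $P\backslash H$ is compact. We abbreviate
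\[
 \cals_k:=\cals_H(A;Y\times\call^k(V)),\qquad\cals_W:=\cals_P(A;Y\times\call^k(W)),
\]
with $\cals_{k+1}:=0$ if $k=\dim V$. The corresponding localizing subcategories are $\cald_k$ and $\cald_W$.

\subsection{Two functors}
Taking stalks at the lattices in $W$ defines
\[
 r\colon\calm_H(A;Y\times\call(V))\to\calm_P(A;Y\times\call(W)),\qquad rM(y,\Lambda):=\colim_{L\supseteq\Lambda}M(y,L).
\]
This functor is exact and preserves sums. It is restriction to $P$ followed by left Kan extension along $L\mapsto L\cap W$. Its right adjoint $s$ is therefore pullback along this map followed by smooth induction. Explicitly, $sN(y,L)$ consists of the functions $f$ on $H$ that are right invariant under some open subgroup and satisfy
\[
 f(h)\in N(hy,hL\cap W),\qquad f(ph)=pf(h)\quad(p\in P).
\]
The actions are $(gf)(h)=f(hg)$ and $(af)(h)=(ha)f(h)$, and the restriction maps are defined pointwise.\footnote{We have $f\in A\cdot sN$. Indeed, let $f$ be invariant under the compact open subgroup $U$, let $h_i$ represent the finite set $P\backslash H/U$, and choose idempotents $e_i$ fixing $f(h_i)$. Any local unit for the finitely many elements $(h_iu)^{-1}e_i$, $u\in U$, fixes $f$.} For a compact open subgroup $U$ fixing $(y,L)$ we have
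\[
 sN(y,L)^U\cong\bigoplus_{h\in P\backslash H/U}N(hy,hL\cap W)^{P\cap hUh^{-1}}.
\]
As $A$ is an $H$-ring, it follows that $s$ is exact and preserves sums.

\begin{lemma}\label{lem:stalks}\
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $M\in\cals_k$, then $rM\in\cals_W$. Moreover $rM=0$ if and only if $M\in\cals_{k+1}$.
\item If $N\in\cals_W$, then $sN\in\cals_k$.
\item If $N\in\cals_W$, then the counit $rsN\to N$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The stalk of $rM$ at $\Lambda\subseteq W$ is the stalk of $M$ at $\Lambda$, and $r$ commutes with stalks in the variables of $Y$. Every compact submodule of $V$ of rank $k$ is an $H$-translate of a lattice in $W$.

(b) Let $f\in sN(y,L)$ and let $(y_a,L_a)\le(y,L)$ be a decreasing sequence. The zero sets of the functions $f|_{(y_a,L_a)}$ are open, $P$-invariant and increasing. Since $P\backslash H$ is compact:
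\begin{itemize}
\item[$(\ast)$] If each $f(h)$ restricts to zero on $(hy_a,hL_a\cap W)$ for some $a$ depending on $h$, then $f$ restricts to zero on $(y_a,L_a)$ for some $a$.
\end{itemize}
Applied to sequences that compute stalks in a variable of $Y$, this shows that $sN$ satisfies the conditions in those variables.

Now let $\Lambda\subseteq L$ be a compact submodule and take $y_a=y$, $L_a=\Lambda+\varpi^aL$. The lattices $hL_a\cap W$ decrease to $h\Lambda\cap W$. As $N\in\cals_W$:
\begin{itemize}
\item[$(\ast\ast)$] If $h\Lambda\cap W$ has rank less than $k$, then $f(h)$ restricts to zero on $(hy,hL_a\cap W)$ for large $a$.
\end{itemize}
If $\Lambda$ has rank less than $k$, this applies to every $h$. By $(\ast)$ the stalk of $sN$ at $\Lambda$ vanishes.

(c) Let $\Lambda$ be a lattice in $W$. The counit sends the class of $f\in sN(y,L)$, $L\supseteq\Lambda$, to $f(1)|_{(y,\Lambda)}$. Suppose this is zero. Since $L_a\cap W=\Lambda$ for large $a$, the condition in $(\ast)$ holds for $h=1$, and hence for $h\in P$. For $h\notin P$ it holds by $(\ast\ast)$, because $hW\ne W$. So the class of $f$ is zero.

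For surjectivity let $m\in N(y,\Lambda)$. Choose $L$ with $L\cap W=\Lambda$, and a compact open subgroup $U$ fixing $(y,L)$ such that $P\cap U$ fixes $m$. The function supported on $PU$ with $f(pu)=pm$ is a preimage.
\end{proof}

\subsection{The fibration sequence}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
The exact, sum-preserving functors $r$ and $s$ pass to an adjunction of derived categories. By Lemma~\ref{lem:stalks} it restricts to an adjunction between $\cald_k$ and $\cald_W$ with invertible counit, and $r$ annihilates $\cald_{k+1}$.

For $M\in\cals_k$ the unit $M\to srM$ is a map in $\cals_k$ that $r$ takes to an isomorphism. Its kernel and cokernel are therefore in $\cals_{k+1}$, so its fiber is in $\cald_{k+1}$. The fiber of the unit preserves colimits in $M$, hence lies in $\cald_{k+1}$ for all $M\in\cald_k$. If $rM=0$, this fiber is $M$. Thus $\cald_{k+1}$ is the kernel of $r\colon\cald_k\to\cald_W$.

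By Lemma~\ref{lem:generators} we can apply~\ref{K:loc}. Do this with $Y\times X$ in place of $Y$. The inclusion of $\cald_{k+1}$ and the functor $r$ are natural in $X$, so we obtain a fibration sequence of functors in $X$. Now apply $\Ob$.
\end{proof}

\section{Additivity and d\'evissage}\label{sec:dev}

\subsection{The height function}

\begin{proof}[Proof of Proposition~\ref{prop:add}]
Fix a lattice $L_0\subseteq V$ and set
\[
 \vol L:=\operatorname{length}(L/L\cap L_0)-\operatorname{length}(L_0/L\cap L_0).
\]
Do the same for $V^*$. An element of $H$ shifts $\vol$ by the negative of the valuation of its determinant, so the shifts on $V$ and $V^*$ are opposite. Hence the \emph{height} $\vol L+\vol L'$ is an $H$-invariant, strictly increasing function on $Z:=\call(V)\times\call(V^*)$. Let $S_m\subseteq S_V$ be the subset of height $m$.

The functor $\iota^*\colon\calm_H(A;Y\times Z)\to\calm_H(A;Y\times S_V)$ that forgets the restriction maps in $Z$ has the left adjoint
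\[
 \iota_!N(y,z)=\bigoplus_{z'\ge z}N(y,z').
\]
Both functors are exact. Let $N$ and $N'$ be complexes concentrated on $Y\times S_m$ and $Y\times S_{m'}$. Then $\iota^*\iota_!N'$ equals $N'$ in height $m'$ and vanishes in larger heights. Therefore
\[
 \RHom(\iota_!N,\iota_!N')=\begin{cases}\RHom(N,N')&m=m';\\0&m>m'.\end{cases}
\]
Moreover $\iota_!$ takes the generators $\sfP_a$ for $Y\times S_V$ to those for $Y\times\call^0(V)\times\call^0(V^*)$, and each of the latter occurs. Since $\calc_H(A;Y\times S_V)=\bigoplus_m\calc_H(A;Y\times S_m)$, it follows from~\ref{K:add} that $\iota_!$ is an equivalence in K-theory. The same holds for $Y\times X$, naturally in $X$.
\end{proof}

\subsection{Locally elliptic isotropy groups}

\begin{lemma}\label{lem:elliptic}
Let $S$ be a smooth $H$-set with locally elliptic isotropy groups. Then $\Ob_H(A;S)\simeq0$. If $A$ is regular, then $\calm_H(A;S)$ is regular coherent.
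\end{lemma}

\begin{proof}
We have $\calm_H(A;S\times X)\simeq\prod_{s\in H\backslash S}\calm_{H_s}(A;X)$, and a finitely generated object has only finitely many non-zero components. So we may assume that $S=\ast$ and that $H$ is an increasing union of compact open subgroups $U_i$.

A generator $\sfP(e,U,x)$ for $H$ is the union of the generators of the same name for the $U_i\supseteq U$. Hence the category of finite sums of generators of $\calm_H(A;X)$ is the colimit, along induction, of the corresponding categories for the $U_i$. This is natural in $X$, so $\Ob_H(A;\ast)\simeq\colim_i\Ob_{U_i}(A;\ast)\simeq0$. It also follows that every finitely presented object of $\calm_H(A)$ is induced from a finitely presented object of some $\calm_{U_i}(A)$. If $A$ is regular, the latter is perfect, and induction preserves this.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dev}]
Let $S$ be the $H$-set underlying $Y$. Taking all restriction maps for $y'<y$ to be zero gives an exact, fully faithful functor $i\colon\calm_H(A;S)\to\calm_H(A;Y)$. By~\eqref{eq:top} it sends $\sfP(e,U,y)$ to $\sfP_1(e,U,y)$. Also by~\eqref{eq:top}, the sets $C_a(y)$ are finite. Filtering $C_a(y)$ by the total colength in $y$, we see that $\sfP_a(e,U,y)$ is an iterated extension of finitely many objects $\sfP_1(e,U_{y'},y')$. So $i$ induces a functor
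\[
 i\colon\calc_H(A;S)\to\calc_H(A;Y)
\]
whose image generates. By Lemma~\ref{lem:elliptic} the standard t-structure restricts to the source. On its heart $i$ is fully faithful, since it takes modules to modules. Let $\Phi(A)$ be the cofiber of $\bfK(i)$. By~\ref{K:dev} we have $\pi_j\Phi(A)=0$ for $j\ge1$.

The generators $\sfP_a$ for $A[t^{\pm1}]$ can be taken to be those for $A$, tensored with $\IZ[t^{\pm1}]$. As they are perfect, the same holds for the mapping complexes between them. Thus replacing $A$ by $A[t^{\pm1}]$ tensors $i$ with $\Perf\IZ[t^{\pm1}]$. By~\ref{K:Bass}, $\Sigma^d\Phi(A)$ is a retract of $\Phi(A[\IZ^d])$. But $A[\IZ^d]$ is regular, so $\pi_j\Phi(A)=0$ for $j\ge1-d$ and all $d$. Hence $\bfK(i)$ is an equivalence.

This applies to $Y\times X$ for every smooth $H$-set $X$, and $i$ is natural in $X$. Therefore $\Ob_H(A;Y)\simeq\Ob_H(A;S)$, which vanishes by Lemma~\ref{lem:elliptic}.
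\end{proof}

\section{From Hecke categories to $\Gamma$-rings}\label{sec:dictionary}

It remains to prove Proposition~\ref{prop:dictionary}. This is a translation between two descriptions of the coefficients, and is independent of Sections~\ref{sec:loc} and~\ref{sec:dev}.

\subsection{A ring with supports}
Choose a neighborhood basis $N_1\supseteq N_2\supseteq\cdots$ of $1\in\Gamma$ consisting of compact open subgroups. For each object $B$ of $\calb$, use~\ref{H:cof} to choose objects $B=B_0,B_1,\dots$ with $\supp B_{j+1}=\supp B_j\cap\alpha^{-1}(N_{j+1})$, and morphisms $i_j\colon B_j\to B_{j+1}$ and $r_j\colon B_{j+1}\to B_j$ with support $\supp B_j$ and $r_j\circ i_j=\id$. The maps
\[
 \calb(B_j,B'_j)\to\calb(B_{j+1},B'_{j+1}),\qquad\varphi\mapsto i'_j\circ\varphi\circ r_j,
\]
are injective and compatible with composition. By~\ref{H:sub} they do not enlarge supports. Define the ring
\[
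 \calr:=\bigoplus_{B,B'}\colim_j\calb(B_j,B'_j),\qquad xy:=y\circ x,
\]
where the product of non-composable elements is zero. Let $e_{B,j}\in\calr$ be the class of $\id_{B_j}$. Then $e_{B',j'}\calr e_{B,j}=\calb(B'_{j'},B_j)$.

If $x$ lies in one summand and is represented by $\varphi_j$ for large $j$, put $\sigma(x):=\bigcap_j\alpha(\supp\varphi_j)^{-1}\subseteq\Gamma$. For general $x$ take the union over its components. Then:
\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item\label{R:supp} $\sigma(x)$ is compact, and empty only for $x=0$. Moreover $\sigma(x\pm y)\subseteq\sigma(x)\cup\sigma(y)$ and $\sigma(xy)\subseteq\sigma(x)\sigma(y)$.
\item\label{R:dec} Given a partition of $\Gamma$ into open sets $D_\nu$, each $x$ is uniquely a finite sum $\sum x_\nu$ with $\sigma(x_\nu)\subseteq D_\nu$.
\item\label{R:unit} Each finite subset of $\calr$ has local units $e$ with $\sigma(e)$ in any given neighborhood of $1$.
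\end{enumerate}
Indeed, \ref{R:supp} follows from~\ref{H:supp}, because decreasing intersections of compact sets commute with finite unions and products. It implies the uniqueness in~\ref{R:dec}. For existence, compactness shows that for large $j$ the finitely many non-empty sets $\supp\varphi_j\cap\alpha^{-1}(D_\nu^{-1})$ are invariant under $\supp B'_j$ on the left and $\supp B_j$ on the right, so~\ref{H:add} applies. For~\ref{R:unit} use finite sums of $e_{B,j}$ with $j$ large.

\subsection{The ring $A$}
Let $C$ be the ring of locally constant, compactly supported functions $\Gamma\to\IZ$. Write $\lambda_gf(\gamma)=f(g^{-1}\gamma)$. For an $\calr$-module $M$, let $C$ act on $C\otimes M$ by multiplication, and let $x\in\calr$ act by
\begin{equation}\label{eq:diagonal}
 x\cdot(f\otimes m):=\sum_{g\in\Gamma/N}\lambda_gf\otimes x_gm.
\end{equation}
Here $N$ is an open subgroup with $\lambda_Nf=\{f\}$, and $x=\sum x_g$ with $\sigma(x_g)\subseteq gN$. Shrinking $N$ does not change the result. Put
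\[
 A:=C\otimes\calr,\qquad(f\otimes x)\xi:=f\cdot(x\cdot\xi)\quad\text{for }\xi\in C\otimes M.
\]
For $M=\calr$ this makes $A$ a ring, and in general it makes $C\otimes M$ an $A$-module. To check associativity for $f\otimes x$, $f'\otimes x'$ and $f''\otimes m$, we may assume by~\ref{R:dec} that $\sigma(x')\subseteq g'N'$ with $N'$ fixing $f''$, and that $\sigma(x)\subseteq gN$ with $N\subseteq g'N'g'^{-1}$ fixing $f'$. Then $\sigma(xx')\subseteq gg'N'$, and both bracketings give $f\cdot\lambda_gf'\cdot\lambda_{gg'}f''\otimes xx'm$. Local units are provided by the elements $1_D\otimes e$, where $e$ is as in~\ref{R:unit} with $\sigma(e)$ in a small compact open subgroup $N$, and $D=ND$ is a large compact open set.

We let $\Gamma$ act on $A$ and on $C\otimes M$ by right translation on $C$. This action is smooth and commutes with~\eqref{eq:diagonal}.

The actions of $f\in C$ and $x\in\calr$ on $A$ agree, on any finite subset, with left multiplication by suitable elements $f\otimes e$ and $1_D\otimes x$. So they commute with right multiplication, and induce actions on every $A$-module $\Xi=A\otimes_A\Xi$. These satisfy $(f\otimes x)\xi=f\cdot(x\cdot\xi)$ and
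\begin{equation}\label{eq:covariance}
 x\cdot(f\cdot\xi)=\sum_{g\in\Gamma/N}\lambda_gf\cdot(x_g\cdot\xi).
\end{equation}

\begin{lemma}\label{lem:Takai}
$A$ is a $\Gamma$-ring, and $M\mapsto C\otimes M$ is an equivalence from $\calr$-modules to $\calm_\Gamma(A)$.
\end{lemma}

\begin{proof}
Let $K$ be a compact subgroup, let $\Xi\to\Xi'$ be onto in $\calm_K(A)$, and let $\xi$ be a preimage of a $K$-invariant $\xi'$. Choose a compact open subgroup $N$, normalized by $K$, such that $K\cap N$ fixes $\xi$. Choose a finite disjoint union $D=\coprod_i\gamma_iKN$ with $1_D\cdot\xi'=\xi'$, and put $D_0=\coprod_i\gamma_iN$. The right translates of $D_0$ under $K/K\cap N$ partition $D$. So $\sum_{k\in K/K\cap N}k(1_{D_0}\cdot\xi)$ is a $K$-invariant preimage of $\xi'$. Thus $A$ is a $\Gamma$-ring.

Now let $\Xi\in\calm_\Gamma(A)$. As a $C$-module it consists of the compactly supported sections of an equivariant sheaf on $\Gamma$, as in~\cite{BZ}. Let $M$ be the stalk at $1$. Sending $\xi$ to the function $\gamma\mapsto(\text{germ of }\gamma\xi\text{ at }1)$ defines an equivariant $C$-linear map $\Xi\to C\otimes M$. It is bijective on all stalks, hence an isomorphism.

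By~\eqref{eq:covariance} the value of $x\cdot\xi$ at $\gamma$ depends only on $\xi$ near $\sigma(x)^{-1}\gamma$. So the action of $\calr$ extends to all locally constant functions $\Gamma\to M$. It commutes with right translations, and therefore preserves the constant functions. This makes $M$ an $\calr$-module, and~\eqref{eq:covariance} for constant $\xi$ says that the action on $C\otimes M$ is~\eqref{eq:diagonal}. We have $\calr M=M$, because $1_N\otimes m$ is fixed by some $1_D\otimes e$ with $\sigma(e)\subseteq N$. The construction of $M$ is natural, and inverse to $C\otimes-$.
\end{proof}

\subsection{Comparison with $\calb[X]$}

\begin{lemma}\label{lem:compare}
For a smooth $\Gamma$-set $X$, the category $\calb[X]$ is equivalent, naturally in $X$, to a full subcategory of finitely generated projective generators of $\calm_\Gamma(A;X)$.
\end{lemma}

\begin{proof}
An equivariant decomposition of the $C$-module $C\otimes M$ indexed by $X$ amounts to a decomposition $M=\bigoplus_{t\in X}M_t$ of its stalk at $1$. The summand for $t$ consists of the functions with $\xi(\gamma)\in M_{\gamma t}$ for all $\gamma$. By~\eqref{eq:diagonal} these summands are $A$-submodules if and only if
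\[
 xM_t\subseteq M_{gt}\quad\text{whenever }\sigma(x)\subseteq g\Gamma_t.
\]
So Lemma~\ref{lem:Takai} identifies $\calm_\Gamma(A;X)$ with the category of $\calr$-modules graded in this way. Maps of $\Gamma$-sets act by coarsening the grading.

Let $e=e_{B,j}$ and $t\in X$ with $\supp B_j\subseteq G_t$. By~\ref{R:supp} and~\ref{R:dec} the module $\calr e$ is graded by
\[
 (\calr e)_{t'}:=\{x\in\calr e\mid\sigma(x)\,t\subseteq\{t'\}\}.
\]
This graded module $\sfP_{B,j,t}$ represents the exact, sum-preserving functor $M\mapsto eM_t$. By~\ref{R:unit} these objects generate.

A map $\sfP_{B',j',t'}\to\sfP_{B,j,t}$ is a morphism $\varphi\colon B'_{j'}\to B_j$ whose class $x$ satisfies $\sigma(x)\,t\subseteq\{t'\}$. By compactness this says that the representatives $\varphi_l$ of $x$ are supported in the open set $D=\{g\in G\mid gt'=t\}$ for large $l$. Each of $\varphi$ and $\varphi_l$ arises from the other by composition with morphisms supported in $G_t$ and $G_{t'}$, and $G_tDG_{t'}=D$. So the condition is $\supp\varphi\subseteq D$, i.e., $\varphi$ is a morphism $(B'_{j'},t')\to(B_j,t)$ in $\calb[X]$.

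Hence $(B,t)\mapsto\sfP_{B,0,t}$ is fully faithful, and $\sfP_{B,j,t}\cong\sfP_{B_j,0,t}$. This functor commutes with the maps induced by $X\to X'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dictionary}]
Lemma~\ref{lem:compare} identifies $\calm_\Gamma(A;X)$ with the modules over $\calb[X]$, and $\calc_\Gamma(A;X)$ with the perfect complexes. This gives the equivalence in K-theory. It remains to show that $A$ is regular. Put $A':=A[\IZ^d]$.

Let $U\subseteq\Gamma$ be compact open. Then $\calm_U(A)\simeq\calm_\Gamma(A;\Gamma/U)$. Passing to objects with $d$ commuting automorphisms identifies $\calm_U(A')$ with the modules over $\calb[\Gamma/U]_\oplus[\IZ^d]$. This category is the direct sum of the corresponding categories for the $G$-orbits in $\Gamma/U$. These orbits have compact open isotropy groups, as $\alpha$ is proper. So $\calm_U(A')$ is regular coherent by the hypothesis on $\calb$.

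Let $K\subseteq\Gamma$ be any compact subgroup and let $M\in\calm_K(A')$ be finitely presented. Write $M$ as the cokernel of a map $\partial$ between finite sums of generators $\ind_{K'}^K(A'e)$. Choose a compact open subgroup $N\subseteq\Gamma$, normalized by $K$, that fixes each $e$ and satisfies $K\cap N\subseteq K'$ for each $K'$. Then $\ind_{K'}^K(A'e)$ is the restriction of $\ind_{K'N}^{KN}(A'e)$. The map $\partial$ is determined by finitely many elements of its target. After shrinking $N$ these are fixed by $N$, and then $\partial$ is $KN$-equivariant. Thus $M$ is the restriction of a finitely presented object of $\calm_{KN}(A')$. That object is perfect, since $KN$ is compact open, and restriction to $K$ preserves perfect objects.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{BL} A.~Bartels and W.~L\"uck, \emph{Algebraic K-theory of reductive $p$-adic groups}, arXiv:2306.03452.

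\bibitem{BLflow} A.~Bartels and W.~L\"uck, \emph{Almost equivariant maps for td-groups}, preprint, 2023.

\bibitem{BLinh} A.~Bartels and W.~L\"uck, \emph{Inheritance properties of the Farrell--Jones Conjecture for totally disconnected groups}, arXiv:2306.01518.

\bibitem{BLnil} A.~Bartels and W.~L\"uck, \emph{Vanishing of Nil-terms and negative K-theory for additive categories}, arXiv:2002.03412.

\bibitem{BZ} I.~N.~Bernstein and A.~V.~Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a non-Archimedean local field}, Russian Math. Surveys \textbf{31} (1976), no.~3, 1--68.

\bibitem{BK} R.~Bezrukavnikov and D.~Kazhdan, \emph{Character values and Hochschild homology}, arXiv:1803.09442.

\bibitem{BGT} A.~J.~Blumberg, D.~Gepner and G.~Tabuada, \emph{A universal characterization of higher algebraic K-theory}, Geom. Topol. \textbf{17} (2013), 733--838.

\bibitem{BuL} R.~Burklund and I.~Levy, \emph{On the K-theory of regular coconnective algebras}, Selecta Math. (N.S.) \textbf{29} (2023); arXiv:2112.14723.

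\bibitem{CM} M.~Cohen and S.~Montgomery, \emph{Group-graded rings, smash products, and group actions}, Trans. Amer. Math. Soc. \textbf{282} (1984), 237--258.

\bibitem{DL} J.~F.~Davis and W.~L\"uck, \emph{Spaces over a category and assembly maps in isomorphism conjectures in K- and L-theory}, K-Theory \textbf{15} (1998), 201--252.

\bibitem{FJ} F.~T.~Farrell and L.~E.~Jones, \emph{Isomorphism conjectures in algebraic K-theory}, J. Amer. Math. Soc. \textbf{6} (1993), 249--297.

\bibitem{Neeman} A.~Neeman, \emph{The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{25} (1992), 547--566.

\bibitem{Quillen} D.~Quillen, \emph{Higher algebraic K-theory.~I}, Lecture Notes in Math. \textbf{341}, Springer, 1973, 85--147.

\bibitem{Saunier} V.~Saunier, \emph{The fundamental theorem of localizing invariants}, Ann. K-Theory \textbf{8} (2023).

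\bibitem{Schlichting} M.~Schlichting, \emph{Negative K-theory of derived categories}, Math. Z. \textbf{253} (2006), 97--134.

\bibitem{Toenies} M.~T\"onies, \emph{K-theory of rank one reductive $p$-adic groups and Bernstein blocks}, arXiv:2407.14929.

\bibitem{Waldhausen} F.~Waldhausen, \emph{Algebraic K-theory of generalized free products}, Ann. of Math. (2) \textbf{108} (1978), 135--256.

\bibitem{Werner} A.~Werner, \emph{Compactification of the Bruhat--Tits building of PGL by lattices of smaller rank}, Doc. Math. \textbf{6} (2001); arXiv:math/0104032.

\end{thebibliography}

\end{document}
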